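\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bV}{\overline{V}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cork}{cork}

\title{Lifting self-dual point configurations to canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperplane cuts a canonical curve of genus $g$ in a self-dual configuration of $2g-2$ points, but for large $g$ most self-dual configurations do not arise in this way. We determine which ones do. For $g\geq13$, we prove that a self-dual configuration in general linear position is a hyperplane section of a possibly singular canonical curve, other than a cone, if and only if its double points impose fewer than $(g-1)(2g-3)$ conditions on cubics. Unless the configuration lies on a surface scroll, the curves through it form a projective space and are the linear sections of a single Gorenstein scheme. This is the zero-dimensional counterpart of the extension theorem of Wahl and Arbarello--Bruno--Sernesi. It rests on a vanishing theorem for the square of the ideal of the points.
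\end{abstract}

\maketitle

\section{Introduction}

Self-dual configurations of $2r$ points in $\PP^{r-1}$ are a classical subject \cite{Cob22,DO88,EP00}. Those in general linear position form a rational moduli space $\mathbf{S}(r,2r)$ of dimension $\binom r2$, and much of their geometry comes from the curves that pass through them. For $r=3$ the points lie on a conic, and Geiger--Schaffler \cite{GS26} followed this conic to the boundary of a compactification of $\mathbf{S}(3,6)$. For arbitrary $r$, the basic examples are the hyperplane sections of canonical curves of genus $g=r+1$. These depend on at most $4g-4$ parameters, so they are special when $g$ is large. This paper is about the \emph{lifting problem} \cite[Section~4]{GHSV24}: given a self-dual configuration, decide whether it is a hyperplane section of a canonical curve, and find all such curves.

For $g\leq8$ a general configuration lifts; see \cite{Bat38,EP00,Pet09}, and \cite{GHSV24,BK24} for algorithms. Stevens \cite[Theorem~4.7]{Ste25} showed that the cone over a general configuration is smoothable exactly when $g\leq8$ or $g=10$. R\'ios Ortiz \cite{RO26} described the lifts of a general section of a general curve, and proved that the lift is unique for $g=10$ and $g\geq12$. These results concern general configurations or general curves. We give a criterion that applies to every point of $\mathbf{S}(r,2r)$.

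Let $\dim V=r$. A configuration $\Gamma\in\mathbf{S}(r,2r)$ is represented by vectors $p_1,\ldots,p_{2r}\in V$ such that
\begin{equation}\label{eq:sd}
p_1^2+\ldots+p_{2r}^2=0\quad\text{in }\Sym^2V.
\end{equation}
Consider the following linear system in the unknowns $v_1,\ldots,v_{2r}\in V$:
\begin{equation}\label{eq:cubic}
p_1^2v_1+\ldots+p_{2r}^2v_{2r}=0\quad\text{in }\Sym^3V.
\end{equation}
It has the trivial solutions $v_1=\ldots=v_{2r}$. Let $\tau(\Gamma)$ be the dimension of the space of solutions modulo the trivial ones. Thus the double points supported on $\Gamma$ impose $2r^2-r-\tau(\Gamma)$ conditions on cubics.

By a \emph{canonical curve} we mean a reduced, arithmetically Gorenstein curve $C\subseteq\PP^r$ with $\omega_C\cong\cO_C(1)$. The cone over $\Gamma$ is always one. A \emph{lift} of $\Gamma$ is a canonical curve, other than a cone, whose scheme-theoretic intersection with the hyperplane $\PP(V)\subseteq\PP^r$ is $\Gamma$. Two lifts are \emph{equivalent} if they differ by a projective transformation that is the identity on $\PP(V)$.

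\begin{theorem}[Theorem~\ref{thm:universal} and Section~\ref{sec:proof}]\label{thm:main}
Let $g=r+1\geq13$, let $\Gamma\in\mathbf{S}(r,2r)$, and put $\tau=\tau(\Gamma)$.
\begin{enumerate}
\item $\Gamma$ has a lift if and only if $\tau>0$.
\item Suppose that $\Gamma$ does not lie on a rational normal surface scroll. Then $\Gamma$ is a linear section of a reduced, arithmetically Gorenstein scheme $X\subseteq\PP^{r-1+\tau}$ of dimension $\tau$ with $\omega_X\cong\cO_X(2-\tau)$. The sections of $X$ by the $r$-planes containing $\Gamma$ are lifts, and every lift is equivalent to exactly one of them. So the lifts of $\Gamma$ form a projective space $\PP^{\tau-1}$.
\end{enumerate}
\end{theorem}

The model for this statement lives one dimension higher. By Wahl \cite{Wah97} and Arbarello--Bruno--Sernesi \cite{ABS17}, a smooth canonical curve of genus at least $11$ and Clifford index at least $3$ is a hyperplane section of a surface other than a cone if and only if its Wahl map $\Phi_C\colon\bigwedge^2H^0(\omega_C)\to H^0(\omega_C^3)$ is not surjective. Ciliberto--Dedieu--Sernesi \cite{CDS20} assembled these surfaces into a universal extension. Wahl located the obstructions in the cohomology of the square of the ideal, and he conjectured the vanishing that was proved in \cite{ABS17}. We follow his plan, so our main task is the analogue of his conjecture for points. Call $\Gamma$ \emph{ordinary} if, for at least one choice of $r-4$ of its points, the projection from them to $\PP^3$ of the remaining points lies on no quadric.

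\begin{theorem}[Theorem~\ref{thm:square} and Theorem~\ref{thm:dichotomy}]
If $\Gamma\in\mathbf{S}(r,2r)$ is ordinary, then every form of degree at least $4$ that is singular along $\Gamma$ lies in the square of the ideal of $\Gamma$. For $r\geq12$, $\Gamma$ is ordinary if and only if it does not lie on a rational normal surface scroll.
\end{theorem}

The proof in \cite{ABS17} uses a general pencil of degree $g-2$ on the curve and the residual plane model. We have no curve to start from, and use Gale duality instead: it turns an obstruction into a skew-symmetric matrix whose columns are quadrics evaluated at the projected points (Section~\ref{sec:square}). In Section~\ref{sec:lifts} we build the branches of the curve at $\Gamma$ order by order and algebraize them, in the spirit of the converse of Abel's theorem \cite{Gri76}. Section~\ref{sec:special} treats the configurations that are not ordinary, all of which turn out to lift.

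For smooth curves we obtain statements of Torelli and Schottky type. The first one replaces the generality assumptions of \cite[Theorem~E]{RO26} by an exact condition.

\begin{theorem}[Section~\ref{sec:wahl}]\label{thm:torelli}
Let $g=r+1\geq13$.
\begin{enumerate}
\item Let $C$ be a smooth canonical curve of genus $g$ and Clifford index at least $3$, and let $\Gamma$ be any hyperplane section of $C$ in general linear position. Then $\tau(\Gamma)=1+\cork\Phi_C$. The curve $C$ is the only lift of $\Gamma$, up to equivalence, if and only if $\Phi_C$ is surjective.
\item The closure of the locus of hyperplane sections of smooth canonical curves is an irreducible component of the determinantal locus $\{\tau>0\}\subseteq\mathbf{S}(r,2r)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Like the surfaces in \cite{Wah97,ABS17}, our lifts may be singular, and we do not claim that they are smoothable. They may also be reducible. The bound $g\geq13$ enters the proof of Theorem~\ref{thm:main} only through Theorem~\ref{thm:dichotomy}. For $g\leq12$ we prove both conclusions of Theorem~\ref{thm:main} for ordinary configurations only.
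\end{remark}

\section{Preliminaries}

We fix notation and collect some elementary facts on projections, scrolls, and the system \eqref{eq:cubic}. We work over $\CC$, assume $r\geq5$, and write $\PP(V)$ for the space of lines in $V$.

\subsection{Self-dual configurations and their projections}

Throughout, $\Gamma\in\mathbf{S}(r,2r)$ is given by vectors $p_l$, $l\in[2r]$, that satisfy \eqref{eq:sd} and any $r$ of which are independent. Let $S=\Sym V^*$, let $I\subseteq S$ be the ideal of $\Gamma$, and let $R=S/I$. Evaluation at the $p_l$ embeds each $R_d$ in $\CC^{2r}$, which carries the standard bilinear form.

\begin{lemma}\label{lem:basic}
With this notation:
\begin{enumerate}
\item $R_d^\perp=R_{2-d}$ for every $d\in\mathbb{Z}$. Thus the linear relations among the $p_l$ are the vectors $(\xi(p_l))_l$ with $\xi\in V^*$, the only relation among the $p_l^2$ is \eqref{eq:sd}, and the $p_l^d$ are independent for $d\geq3$.
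\item Every nonzero element of $I_2$ is irreducible. Every $Q\in S_2$ satisfies $\sum_lQ(p_l)=0$, so a quadric containing all but one of the points contains $\Gamma$.
\item $I$ is generated in degrees at most $4$, and $R$ is Gorenstein with canonical module $R(2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unions of hyperplanes show that any $2r-1$ of the points impose independent conditions on quadrics, and that all $2r$ do so on cubics. By \eqref{eq:sd}, $R_d$ is orthogonal to $R_{2-d}$, and (1) follows by counting dimensions. For (2), two hyperplanes contain at most $2r-2$ of the points. The bound in (3) holds because $R_3=\CC^{2r}$. For the rest of (3), see \cite[Section~7]{EP00}.
\end{proof}

For $A\subseteq[2r]$, let $H_A\subseteq V^*$ be the space of linear forms vanishing at the $p_a$, $a\in A$. Let $\Gamma_A\subseteq\PP(H_A^*)$ be the projection of the points $p_l$, $l\notin A$. It is in general linear position, and the quadrics containing it are the elements of $I_2\cap\Sym^2H_A$. So Lemma~\ref{lem:basic}~(2) applies to $\Gamma_A$ too. By Lemma~\ref{lem:basic}~(1), the space of relations among the $p_l$, $l\notin A$, is $H_A$. In other words, these points are Gale dual to $\Gamma_A$.

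\begin{definition}
A set $A\subseteq[2r]$ with $r-4$ elements is \emph{good} if $\Gamma_A\subseteq\PP^3$ lies on no quadric. The configuration $\Gamma$ is \emph{ordinary} if it has a good set.
\end{definition}

\subsection{Scrolls}

A $2\times m$ matrix of linear forms is \emph{$1$-generic} if invertible row and column operations never produce a zero entry. In that case any two independent combinations of its columns have a nonzero determinant. The minors define a rational normal scroll of codimension $m-1$, possibly a cone, and every such scroll arises in this way \cite[Chapter~6 and Appendix~2H]{Eis05}. Unless we say otherwise, \emph{scroll} means a two-dimensional one. For example, a rational normal curve lies on a scroll, as one sees by deleting a column of its matrix.

\begin{lemma}\label{lem:scroll}
A $2\times m$ matrix with entries in $V^*$ that has linearly independent rows, linearly independent columns, and rank at most $1$ at each $p_l$ is $1$-generic. If $\Gamma$ lies on a scroll, then it is not ordinary.
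\end{lemma}

\begin{proof}
Suppose that row and column operations produce a column $(0,h)$. Then $h\neq0$, and $hk\in I_2$ for each entry $k$ of the first row. By Lemma~\ref{lem:basic}~(2) this row is zero, a contradiction.

Now let $\Gamma$ lie on the scroll of a $2\times(r-2)$ matrix, and let $|A|=r-4$. Vanishing at a point of $\Gamma$ is at most one condition on a combination of the columns. So two independent combinations have entries in $H_A$, and their determinant is a quadric containing $\Gamma_A$.
\end{proof}

\subsection{Relations among tangent spaces}

The ring $S$ acts on $\Sym V$ by differentiation. We write $G\circ F$ for this action, and $Q(\cdot,\cdot)$ for the polar form of a quadric $Q$. For $\xi\in V^*$ and $Q\in I_2$ we have
\begin{equation}\label{eq:diff}
\xi\circ p_l^{d-1}v=p_l^{d-2}\big((d-1)\xi(p_l)v+\xi(v)p_l\big),\qquad Q\circ p_l^{d-1}v=2(d-1)Q(p_l,v)\,p_l^{d-2}.
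\end{equation}
Let $I^{(2)}$ be the ideal of forms singular along $\Gamma$. In $\Sym^dV$, the annihilator of $I_d$ is the span of the $p_l^d$, and the annihilator of $I^{(2)}_d$ is $\sum_lp_l^{d-1}V$. Hence the space
\[
\Rel_d=\Big\{(v_l)\in V^{2r}\ \Big|\ \sum_lp_l^{d-1}v_l=0\Big\}
\]
is dual to $H^1(\cI_\Gamma^2(d))$. By definition, $\dim\Rel_3=r+\tau(\Gamma)$.

\begin{lemma}\label{lem:descend}
If $\Rel_d\neq0$ for some $d\geq4$, then $\tau(\Gamma)>0$.
\end{lemma}

\begin{proof}
Take $0\neq(v_l)\in\Rel_d$ and put $\phi_l(\xi)=(d-1)\xi(p_l)v_l+\xi(v_l)p_l$. By \eqref{eq:diff}, $(\phi_l(\xi))_l\in\Rel_{d-1}$. If $v_l\neq0$, the image of $\phi_l$ is $\langle p_l,v_l\rangle$. So $\Rel_{d-1}\neq0$, and we may assume $d=4$. If $\tau(\Gamma)=0$, all the maps $\phi_l$ coincide. Their common image then contains every $p_l$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose that $\Gamma$ does not lie on a scroll.
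\begin{enumerate}
\item If $l\neq m$ and $Q(p_l,v)=Q(p_m,w)$ for all $Q\in I_2$, then $v\in\langle p_l,p_m\rangle$.
\item $\Rel_d=0$ for all $d\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We can write $2(p_lv-p_mw)=\sum_kz_kp_k^2$. Differentiating by $h\in H_{\{l,m\}}$ gives a linear relation among the $p_k$. So there is $h'\in V^*$ with $h'(p_l)=-h(v)$, $h'(p_m)=h(w)$, and $h'(p_k)=z_kh(p_k)$ for $k\neq l,m$. As $h$ runs over a basis, the columns $(h,h')$ form a $2\times(r-2)$ matrix of rank at most $1$ on $\Gamma$. By Lemma~\ref{lem:scroll} its rows are dependent. Hence $h'$ is a multiple of $h$, and $h(v)=0$ for all $h\in H_{\{l,m\}}$.

(2) Let $(v_l)\in\Rel_d$ and $Q\in I_2$. By \eqref{eq:diff} and Lemma~\ref{lem:basic}~(1), $Q(p_l,v_l)$ does not depend on $l$. So $v_l\in\langle p_l\rangle$ by (1), and $v_l=0$ because the $p_l^d$ are independent.
\end{proof}

\section{The square of the ideal of an ordinary configuration}\label{sec:square}

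This section proves the vanishing theorem on which the construction of lifts depends.

\begin{theorem}\label{thm:square}
If $\Gamma$ is ordinary, then $(I^2)_d=I^{(2)}_d$ for all $d\geq4$.
\end{theorem}

The essential case is $d=4$, and we begin with the linear algebra problem to which it reduces. Consider the commutative product
\[
*\colon(V\otimes V)\times(V\otimes V)\to\textstyle\bigwedge^2V\otimes\bigwedge^2V,\qquad(u\otimes v)*(u'\otimes v')=(u\wedge u')\otimes(v\wedge v').
\]
We identify $\Sym^2V$ with the symmetric tensors, so that $p^2=p\otimes p$.

\begin{definition}
A \emph{syzygy} is a tuple $(c_l)\in(\Sym^2V)^{2r}$ with $\sum_lp_l^2*c_l=0$. It is \emph{trivial} if it is a sum of syzygies of the following three types:
\[
\text{(a) }c_l=c\text{ for all }l,\qquad\text{(b) }c_l=p_lv_l,\qquad\text{(c) }c_l=\sum_m\epsilon_{lm}p_m^2\text{ with }\epsilon_{lm}=-\epsilon_{ml}.
\]
\end{definition}

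\begin{proposition}\label{prop:syzygy}
If $\Gamma$ is ordinary, then every syzygy is trivial.
\end{proposition}

Fix a good set $A$. Put $B=[2r]\setminus A$, $U=\langle p_a\mid a\in A\rangle$, $\bV=V/U$ and $H=H_A=\bV^*$. A bar denotes the image in $\bV$. Goodness says that evaluation embeds $\Sym^2H$ in $\CC^B$.

We use the following observation twice. Let $A'\subseteq A$ and $V'=V/\langle p_a\mid a\in A\setminus A'\rangle$. The kernel of the surjection $\CC^B\to V'$, $e_l\mapsto p_l$, is $H_{A'}$. So the kernel of $\bigwedge^2\CC^B\to\bigwedge^2V'$ is $H_{A'}\wedge\CC^B$. Hence, if elements $w_{lm}$ of a vector space $Y$ satisfy $\sum_{l,m\in B}w_{lm}\otimes p_l\wedge p_m=0$ in $Y\otimes\bigwedge^2V'$, there are $\beta_m\in Y\otimes H_{A'}$, viewed as linear maps $V\to Y$, with
\begin{equation}\label{eq:beta}
w_{lm}-w_{ml}=\beta_m(p_l)-\beta_l(p_m)\qquad(l,m\in B).
\end{equation}
This identity is preserved if we replace each $\beta_m$ by $\beta_m-\beta(\cdot,p_m)$, where $\beta\in Y\otimes\Sym^2H_{A'}$ is a symmetric bilinear map.

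\subsection{Projection from the good set}

\begin{lemma}\label{lem:step1}
Modulo trivial syzygies, every syzygy satisfies
\begin{equation}\label{eq:normal}
c_l=\sum_{a,b\in A,\ a\neq b}f^{ab}_l\,p_a\otimes p_b\quad\text{for all }l\in B,\qquad\text{where }f^{ab}=f^{ba}\in\CC^B.
\end{equation}
\end{lemma}

\begin{proof}
For $l\in B$, write the image of $c_l$ in $\bV\otimes V$ as $c_l'=\sum_{m\in B}c_{lm}\otimes p_m$. Projecting the syzygy to $\bigwedge^2\bV\otimes\bigwedge^2V$ kills the terms indexed by $A$. So \eqref{eq:beta} gives $\beta_m\in\bigwedge^2\bV\otimes H$ with
\begin{equation}\label{eq:beta1}
\bar p_l\wedge c_{lm}-\bar p_m\wedge c_{ml}=\beta_m(p_l)-\beta_l(p_m).
\end{equation}
Identify $\bigwedge^4\bV$ with $\CC$ and put $q_m(x)=\bar x\wedge\bar p_m\wedge\beta_m(x)$, an element of $\Sym^2H$. Wedging \eqref{eq:beta1} with $\bar p_l\wedge\bar p_m$ shows that the matrix $(q_m(p_l))$ is skew-symmetric. Its columns lie in $\Sym^2H\subseteq\CC^B$. Therefore $q_m(x)=\Omega(x,p_m)$ for some $\Omega\in\bigwedge^2\Sym^2H$.

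The representation $\bigwedge^2\Sym^2H$ of $\mathrm{SL}(\bV)$ is irreducible. So the nonzero equivariant map that sends $\beta\in\bigwedge^2\bV\otimes\Sym^2H$ to $\bar x\wedge\bar y\wedge\beta(x,y)$ is onto it. Subtracting $\beta(\cdot,p_m)$ from $\beta_m$ for a preimage $\beta$ of $\Omega$, we may assume that every $q_m$ is zero. This means that $\bar x\wedge\beta_m(x)$ vanishes in $\bigwedge^3(\bV/\bar p_m)$. By exactness of the Koszul complex,
\[
\beta_m(x)=\bar x\wedge u_m+\bar p_m\wedge\alpha_m(x)\qquad\text{with }u_m\in\bV,\ \alpha_m\in\bV\otimes H.
\]
Now \eqref{eq:beta1} reads
\[
\bar p_l\wedge\big(c_{lm}-u_m+\alpha_l(p_m)\big)=\bar p_m\wedge\big(c_{ml}-u_l+\alpha_m(p_l)\big).
\]
For $l\neq m$ both sides equal $\epsilon_{lm}\,\bar p_l\wedge\bar p_m$, for a skew-symmetric matrix $\epsilon$. Since $\sum_{m\in B}\alpha_l(p_m)\otimes p_m=0$, we get
\[
c'_l\equiv c'+\sum_{m\in B}\epsilon_{lm}\,\bar p_m\otimes p_m\pmod{\bar p_l\otimes V+\bV\otimes p_l},\qquad\text{where }c'=\sum_{m\in B}u_m\otimes p_m.
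\]
The image of $c'$ in $\bigwedge^2\bV$ lies in $\bar p_l\wedge\bV$ for every $l$, so it is zero. Thus $c'$ is the image of a symmetric tensor. After subtracting syzygies of types (a) and (c), we have $c'_l\in\bar p_l\otimes V+\bV\otimes p_l$. As $c_l$ is symmetric, this says that $c_l\in\Sym^2U+p_lV$. Type (b) removes the second summand, and type (c) removes the terms $p_a^2$ from the first.
\end{proof}

\subsection{Restoring one point of the good set}

\begin{lemma}\label{lem:step2}
If a syzygy satisfies \eqref{eq:normal}, then each function $f^{ab}$ is constant on $B$.
\end{lemma}

\begin{proof}
For $a\in A$, choose $\xi_a\in V^*$ with $\xi_a(p_b)=\delta_{ab}$ for all $b\in A$. Apply $h\wedge\xi_a$, with $h\in H$, to the first factor of the syzygy, and reduce the second factor modulo $p_a$. The terms indexed by $A$ disappear, and we obtain
\begin{equation}\label{eq:star}
\sum_{l\in B}\bar p_l\otimes p_l\wedge u^a_l=0\quad\text{in }\bV\otimes\textstyle\bigwedge^2(V/p_a),\qquad\text{where }u^a_l=\displaystyle\sum_{b\neq a}f_l^{ab}p_b.
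\end{equation}
Put $\theta^{ab}(h)=\sum_{l\in B}f^{ab}_lh(p_l)p_l$. Then \eqref{eq:star} says that $\sum_{b\neq a}\theta^{ab}(h)\wedge p_b\equiv0$ modulo $p_a$. By Cartan's lemma, $\theta^{ab}(h)\in U$, which means that $f^{ab}$ is orthogonal to $\Sym^2H$ in $\CC^B$. By the same lemma, applied for every $a$, the number $\xi_c(\theta^{ab}(h))$ is symmetric in the distinct indices $a,b,c$.

Fix $a$. Let $H'=H\oplus\CC\xi_a$, $P=H\cdot H'\subseteq S_2$ and $N=P\cap I_2$. The elements of $P$ vanish on $A$, so $N$ is the kernel of $P\to\CC^B$. Each element of $N$ has the form $\xi_ah-q$ with $h\in H$ and $q\in\Sym^2H$. It is determined by $h$, because $A$ is good.

\smallskip
\textbf{Case 1: $\dim N\geq3$.} If $\xi_ah-q\in N$, then $\xi_a(\theta^{bc}(h))=\sum_lf_l^{bc}q(p_l)=0$ for all $b\neq c$. By the symmetry above, $\theta^{ab}(h)\in\langle p_b\rangle$. These $h$ form a space of dimension at least $3$, so $\theta^{ab}$ kills two independent forms $h_1,h_2\in H$. Then $f^{ab}h_i$ is a relation among the $p_l$, $l\in B$, so it agrees on $B$ with some $h_i'\in H$. The quadric $h_1h_2'-h_2h_1'$ contains $\Gamma_A$, hence is zero, and $h'_i=\lambda h_i$ for a constant $\lambda$. So $f^{ab}-\lambda$ is supported on the at most two points of $\Gamma_A$ on the line $h_1=h_2=0$. It is also orthogonal to $\Sym^2H$, so it is zero.

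\smallskip
\textbf{Case 2: $\dim N\leq2$.} Let $\{Q_i\}$ be a basis of $N$. The $Q_i$ are irreducible, and they have degree exactly $1$ in $\xi_a$. Write $u_l^a=\sum_{m\in B}u_{lm}p_m$. By \eqref{eq:star} and \eqref{eq:beta}, there are $\beta_m\in\bV\otimes H'$ with
\begin{equation}\label{eq:beta2}
u_{lm}\bar p_l-u_{ml}\bar p_m=\beta_m(p_l)-\beta_l(p_m).
\end{equation}
Put $q_m(x)=\bar x\wedge\bar p_m\wedge\beta_m(x)$, an element of $\bigwedge^3\bV\otimes P$. As before, $(q_m(p_l))$ is skew-symmetric. Choose a complement $P'$ of $N$ in $P$. As $P'$ embeds in $\CC^B$, there is $\Omega\in\bigwedge^3\bV\otimes\bigwedge^2P'$ with
\begin{equation}\label{eq:omega}
q_m(x)-\Omega(x,p_m)\in\textstyle\bigwedge^3\bV\otimes N\qquad\text{for all }m\in B.
\end{equation}

We now modify $\Omega$ inside $\bigwedge^3\bV\otimes\bigwedge^2P$, keeping \eqref{eq:omega}, so that $\bar x\wedge\Omega(x,y)=0$. Since $\bar x\wedge q_m(x)=0$, each cubic $\bar x\wedge\Omega(x,p_m)$ lies in $H\cdot N$. Hence
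\[
\bar x\wedge\Omega(x,y)=\sum_iQ_i(x)\,\bar x\wedge\nu_i(y)\qquad\text{for some }\nu_i\in\textstyle\bigwedge^3\bV\otimes P'.
\]
Subtract $\sum_i\big(Q_i(x)\nu_i(y)-Q_i(y)\nu_i(x)\big)$ from $\Omega$. Then $\bar x\wedge\Omega(x,y)=\sum_iQ_i(y)K_i(x)$, where $K_i(x)=\bar x\wedge\nu_i(x)$. Setting $y=x$ gives $\sum_iQ_iK_i=0$. If $\dim N\leq1$, this forces $K_i=0$, as desired. If $\dim N=2$, then $K_1=\ell Q_2$ and $K_2=-\ell Q_1$ for a linear form $\ell\in H'$. The $K_i$ have degree at most $1$ in $\xi_a$, so $\ell\in H$, say $\ell(x)=\bar x\wedge\lambda$ with $\lambda\in\bigwedge^3\bV$. It then suffices to subtract $\big(Q_1(y)Q_2(x)-Q_2(y)Q_1(x)\big)\lambda$ from $\Omega$.

By skew-symmetry we also have $\bar y\wedge\Omega(x,y)=0$. The Buchsbaum--Rim complex of the generic $2\times4$ matrix with rows $\bar x,\bar y$ is exact \cite[Section~A2.6]{Eis95}. Therefore $\Omega(x,y)=\bar x\wedge\bar y\wedge\beta(x,y)$ for some $\beta\in\bV\otimes H'\otimes H'$, which we may symmetrize. Subtract $\beta(\cdot,p_m)$ from $\beta_m$. Then $q_m\in\bigwedge^3\bV\otimes N$ by \eqref{eq:omega}. There is no nonzero relation with linear coefficients among the $Q_i$, so $\bar x\wedge q_m(x)=0$ forces $q_m=0$.

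By exactness of the Koszul complex, $\beta_m(x)=\kappa_m\bar x+\alpha_m(x)\bar p_m$ with $\kappa_m\in\CC$ and $\alpha_m\in H'$. So \eqref{eq:beta2} gives $u_{lm}=\kappa_m-\alpha_l(p_m)$ for $l\neq m$. Since $\sum_{m\in B}\alpha_l(p_m)p_m\equiv0$ modulo $p_a$, we obtain $u_l^a\equiv u+\lambda_lp_l$ modulo $p_a$, where $u=\sum_m\kappa_mp_m$ and $\lambda_l\in\CC$. But $u^a_l\in U$, so $\bar u=-\lambda_l\bar p_l$ for all $l$, and every $\lambda_l$ is zero. Thus $u^a_l$ does not depend on $l$.
\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{proof}[Proof of Proposition~\ref{prop:syzygy}]
By Lemmas~\ref{lem:step1} and~\ref{lem:step2}, after subtracting a further syzygy of type (a) we have $c_l=0$ for all $l\in B$. Complete the $p_a$, $a\in A$, to a basis of $V$, and let $\xi_a$ be the element of the dual basis that corresponds to $p_a$. Using type (b), assume $c_a(\xi_a,\cdot)=0$. Evaluate $\sum_{b\in A}p_b^2*c_b=0$ on $(\xi_a\wedge\xi)\otimes(\xi_a\wedge\eta)$, where $\xi,\eta\neq\xi_a$ belong to the dual basis. This gives $c_a(\xi,\eta)=0$ unless $\xi=\eta=\xi_b$ with $b\in A$, in which case it gives $c_a(\xi_b,\xi_b)+c_b(\xi_a,\xi_a)=0$. So the syzygy is of type (c).
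\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
Let $F\in\Sym^dV$ be annihilated by $(I^2)_d$. We show by induction on $d$ that $F\in\sum_lp_l^{d-1}V$.

Let $d=4$. The symmetric bilinear form $(Q,Q')\mapsto QQ'\circ F$ on $S_2$ vanishes on $I_2\times I_2$. So there are $c_l\in S_2^*=\Sym^2V$ with
\[
QQ'\circ F=\sum_l\big(Q(p_l)c_l(Q')+Q'(p_l)c_l(Q)\big).
\]
The left side takes the same value at $(\xi\eta,\xi'\eta')$ and at $(\xi\eta',\xi'\eta)$. The difference of the two right sides is the value of $\sum_lp_l^2*c_l$ on $(\xi\wedge\xi')\otimes(\eta\wedge\eta')$. Hence $(c_l)$ is a syzygy, and it is trivial by Proposition~\ref{prop:syzygy}. Taking $Q=Q'=\xi^2$ shows that $12F=\sum_lp_l^2c_l$. Types (a) and (c) contribute zero to this sum, and type (b) contributes $\sum_lp_l^3v_l$.

Let $d\geq5$. By induction, $\xi\circ F=\sum_lp_l^{d-2}\phi_l(\xi)$ for linear maps $\phi_l\colon V^*\to V$. For $Q\in I_2$, the form $Q\circ F$ is annihilated by $I_{d-2}$, so it equals $\sum_l\lambda_lp_l^{d-2}$. Computing $Q\xi\circ F$ in two ways, we see that $2Q(p_l,\phi_l(\xi))-\lambda_l\xi(p_l)$ does not depend on $l$. By Lemmas~\ref{lem:scroll} and~\ref{lem:rigid}, $\phi_l(\xi)\in\langle p_l\rangle$ whenever $\xi$ vanishes at $p_l$ and at two other points of $\Gamma$. Such forms span $H_{\{l\}}$, so $\phi_l(\xi)\equiv(d-1)\xi(p_l)v_l$ modulo $p_l$ for some $v_l\in V$. All first derivatives of $F'=F-\sum_lp_l^{d-1}v_l$ now lie in the span of the $p_l^{d-1}$. So $F'$ is annihilated by $S_1I_{d-1}=I_d$, and it lies in the span of the $p_l^d$.
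\end{proof}

\section{Formal branches and canonical curves}\label{sec:lifts}

In this section we translate the lifting problem into conditions on power series, and we solve them for ordinary configurations. Let $x_0$ be the last coordinate on $\PP^r=\PP(V\oplus\CC)$, and identify the chart $x_0\neq0$ with $V$.

\subsection{The residue conditions}

\begin{definition}
A \emph{formal curve} through $\Gamma$ is a tuple of series
\[
\gamma_l(s)=p_ls^{-1}+v_{l,1}+v_{l,2}s+v_{l,3}s^2+\ldots\in V((s)),\qquad l\in[2r],
\]
such that $\mu(G):=\sum_l\Res G(\gamma_l)\,s\,ds$ vanishes for all $G\in S$. A formal curve \emph{over} a vector space $T$ is defined in the same way, with each $v_{l,k}$ a homogeneous polynomial map $T\to V$ of degree $k$.
\end{definition}

A formal curve gives one over $T=\CC$ if we replace $v_{l,k}$ by $t^kv_{l,k}$. The vanishing of $\mu$ on $S_d$ is automatic for $d\leq2$. For $d\geq3$ it reads
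\begin{equation}\label{eq:order}
d\sum_lp_l^{d-1}v_{l,d-2}+F_d=0,
\end{equation}
where $F_d$ is the coefficient of $s^{d-2}$ in $\sum_l(p_l+v_{l,1}s+\ldots+v_{l,d-3}s^{d-3})^d$. In particular $F_3=0$, and the first condition is \eqref{eq:cubic}.

\begin{remark}\label{rem:branches}
Suppose we are given formal branches $\gamma_l$ in $V$, each with a simple pole in the direction $p_l$, and $1$-forms $\eta_l$ with a simple zero, such that $\sum_l\Res G(\gamma_l)\eta_l=0$ for all $G\in S$. In parameters with $\eta_l=s\,ds$, the leading coefficients $\lambda_lp_l$ satisfy $\sum_l\lambda_l^2p_l^2=0$. So the $\lambda_l^2$ are all equal, and rescaling the parameters gives a well-defined formal curve.

By the residue theorem, this applies to any projective Gorenstein curve with a morphism to $\PP^r$ for which $\cO(1)$ pulls back to the dualizing sheaf and the divisor $x_0=0$ maps isomorphically onto $\Gamma$. One takes for the $\eta_l$ the germs of the differential $x_0$. In particular, every canonical curve with hyperplane section $\Gamma$ gives a formal curve. It is the Zariski closure of these branches, because each of its components meets $\Gamma$.
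\end{remark}

\begin{proposition}\label{prop:algebraize}
Let $(\gamma_l)$ be a formal curve over $T$. There is a reduced, arithmetically Gorenstein scheme $X\subseteq\PP(V\oplus T)$ of dimension $\dim T$ with $X\cap\PP(V)=\Gamma$ and $\omega_X\cong\cO_X(2-\dim T)$. For $0\neq t\in T$, the section $X\cap\PP(V\oplus\CC t)$ is a canonical curve whose branches at $\Gamma$ are the $\gamma_l$ evaluated at $t$.
\end{proposition}

\begin{proof}
Put $\Lambda=\Sym T^*$. Let $\mathcal{R}$ be the image of the $\Lambda$-algebra map $\Lambda\otimes S\to\Lambda((s))^{2r}$, $G\mapsto(G(\gamma_l))_l$. It is reduced. It is also graded, because the $\gamma_l$ are homogeneous of degree $1$ if $s$ has degree $-1$.

Let $G(\gamma)=\lambda s^{-j}+\ldots$ be an element of $\mathcal{R}$, with $0\neq\lambda\in\Lambda^{2r}$ and $j\in\mathbb{Z}$. For all $G'\in S_{2-j}$ we have
\begin{equation}\label{eq:leading}
\sum_l\lambda_lG'(p_l)=\mu(GG')=0.
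\end{equation}
So $\lambda\in\Lambda\otimes R_j$ by Lemma~\ref{lem:basic}~(1). In particular $j\geq0$, and we can lower $j$ by subtracting an element of $\Lambda\otimes S_j$ from $G$. It follows that any homogeneous forms giving a basis of $R$ span $\mathcal{R}$ over $\Lambda$. Their leading terms show that they are independent. So $\mathcal{R}$ is free over $\Lambda$ and $\mathcal{R}/T^*\mathcal{R}=R$. By Lemma~\ref{lem:basic}~(3), $X=\operatorname{Proj}\mathcal{R}$ and its sections are arithmetically Gorenstein with the stated dualizing sheaves. A curve section is smooth at the points of $\Gamma$, hence generically reduced, hence reduced. It contains the given branches by construction.
\end{proof}

\subsection{The universal extension}

\begin{theorem}\label{thm:universal}
If $\Gamma$ is ordinary, then both conclusions of Theorem~\ref{thm:main} hold for $\Gamma$, with no restriction on $r$.
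\end{theorem}

\begin{proof}
Let $T\subseteq\Rel_3$ be a complement of the trivial solutions, and let $v_{l,1}\colon T\to V$ be the projections. We extend these to a formal curve over $T$. Let $d\geq4$. Suppose that the $v_{l,k}$ with $k\leq d-3$ have been chosen so that $\mu$ vanishes in degrees less than $d$, and set the later coefficients to zero for now.

Let $G\in I_e$ with $2\leq e\leq d-2$. Then $G(\gamma)$ has a pole of order less than $e$. For $j\geq1$, equation \eqref{eq:leading} involves $\mu$ only in degrees at most $e+1<d$. So the reduction in the previous proof yields $\widetilde G\in\Lambda\otimes S$, equal to $G$ plus terms of lower degree in $S$, such that $\widetilde G(\gamma)$ has no pole. For $G'\in I_{d-e}$ we deduce
\[
\mu(GG')=\mu(\widetilde G\widetilde G')=0.
\]
Thus $F_d\in\Lambda_{d-2}\otimes\Sym^dV$ is annihilated by $(I^2)_d$. By Theorem~\ref{thm:square}, equation \eqref{eq:order} has a solution $v_{l,d-2}\in\Lambda_{d-2}\otimes V$. This completes the induction. Let $X$ be the scheme given by Proposition~\ref{prop:algebraize}.

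For $0\neq v=(v_l)\in T$, the curve $C_v=X\cap\PP(V\oplus\CC v)$ has tangent lines $v_l+\CC p_l$ at $\Gamma$. Suppose that they all pass through a point $w$, so that $v_l=w+\lambda_lp_l$. Then $\sum_l\lambda_lp_l^3=0$, so all $\lambda_l$ vanish and $v$ is trivial, a contradiction. Hence $C_v$ is not a cone, and it is a lift.

Conversely, let $C$ be a lift with formal curve $(\gamma_l)$. After a translation of $V$, its first coefficient $v=(v_{l,1})$ lies in $T$. By \eqref{eq:order} and Lemma~\ref{lem:rigid}~(2), $v$ determines all later coefficients. So $v\neq0$, since $C$ is not a cone, and $C=C_v$. Finally, the equivalences are the maps $x\mapsto\lambda x+w$ of $V$. Comparing tangent lines as above shows that $C_v$ and $C_{v'}$ are equivalent only if $v$ and $v'$ are proportional.
\end{proof}

\begin{remark}
The proof computes the lift by linear algebra. Given a nontrivial solution $(v_l)$ of \eqref{eq:cubic}, solve $2\sum_lp_l^3w_l+3\sum_lp_l^2v_l^2=0$. Each $Q\in I_2$ then extends to the equation $Q+\ell x_0+cx_0^2$ of the curve, where for all $l$
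\[
\ell(p_l)=-2Q(p_l,v_l),\qquad c=-Q(v_l)-\ell(v_l)-2Q(p_l,w_l).
\]
\end{remark}

\section{Configurations that are not ordinary}\label{sec:special}

We show that for $r\geq12$ the remaining configurations lie on scrolls, and that every configuration on a scroll lifts. We cannot assume uniform position, so the classification uses only general linear position and Lemma~\ref{lem:basic}~(2).

\begin{theorem}\label{thm:dichotomy}
Let $r\geq12$. Then $\Gamma$ is ordinary if and only if it does not lie on a scroll.
\end{theorem}

\subsection{Projections to \texorpdfstring{$\PP^4$}{P4}}

\begin{lemma}\label{lem:P4}
Suppose that $r\geq12$ and that $\Gamma$ is not ordinary. If $|A|=r-5$, then $\Delta=\Gamma_A\subseteq\PP^4$ lies on a cubic scroll.
\end{lemma}

\begin{proof}
Let $W$ be the space of quadrics through $\Delta$, and let $Y$ be its base scheme. By hypothesis, each $p\in\Delta$ is a singular point of some nonzero $Q_p\in W$. A nonzero member of $W$ is irreducible, so it is singular at no more than two points of $\Delta$. In particular $\dim W\geq2$. If $\dim W=2$, then $Q(p,p')=0$ for all $Q\in W$ whenever $Q_p$ and $Q_{p'}$ are independent. For fixed $p$ these $p'$ span $\PP^4$, so every $Q\in W$ is singular at every $p$, which is false. Thus $\dim W\geq3$.

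Cut $\PP^4$ successively by general members of $W$, setting aside at each stage the components that lie in $Y$. This gives the B\'ezout inequality (see \cite{Vog84})
\begin{equation}\label{eq:bezout}
\sum_Zm_Z\,2^{\dim Z}\deg Z\leq16.
\end{equation}
Here $Z$ runs over the irreducible components of $Y$, each $m_Z$ is a positive integer, and $m_Z$ is the multiplicity of $Y$ along $Z$ when $\operatorname{codim}Z=\dim W$. Since $|\Delta|=r+5\geq17$, some component $D$ contains more than $2^{\dim D}\deg D$ points of $\Delta$. A degenerate component contains at most $\dim D+\deg D$ of them, so $D$ is nondegenerate.

If $D$ is a surface, it lies on three independent quadrics, so it is a cubic scroll and equals $Y$. We may therefore assume that $D$ is a curve of degree $d$, with $4\leq d\leq8$, containing more than $2d$ points of $\Delta$.

Suppose that $\dim W=3$. On the normalization $\widetilde D$, the differentials of the quadrics map $W\otimes\cO$ to the rank $3$ bundle $\ker\big(\Omega_{\PP^4}(2)|_{\widetilde D}\to\Omega_{\widetilde D}(2)\big)$. This bundle has degree at most $d+2+\rho$, where $\rho$ is the degree of the ramification divisor of $\widetilde D\to\PP^4$. Castelnuovo's bound gives $\rho\leq p_a(D)\leq d-3$. The determinant of the map vanishes above each point of $\Delta\cap D$, so it vanishes identically, and $m_D\geq2$. By \eqref{eq:bezout}, $Y$ is then supported on a rational normal quartic. This gives $\dim W=6$, a contradiction.

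So $\dim W\geq4$. Let $W_D\supseteq W$ be the space of quadrics through $D$. A general hyperplane section of $D$ consists of $d$ points of $\PP^3$ in general linear position, so $\dim W_D\leq10-\min(d,7)$. Hence $d\leq6$, and the ideal of that section is generated by quadrics. If $\dim W_D=10-d$, they all lift to $D$, so $D$ is arithmetically Cohen--Macaulay and $p_a(D)=d-4$. Otherwise $D$ is a smooth rational quintic and $W_D=W$. In each case we find a scroll whose three quadrics lie in $W$.

\smallskip
\textbf{Sextic of genus $2$.} Here $W=W_D$. If $D$ has a point of multiplicity at least $3$, it lies on the cone over a twisted cubic with that vertex. Otherwise $D$ is Gorenstein, and the multiplication of $H^0(\omega_D)$ with $H^0(\omega_D^{-1}(1))$ gives a $1$-generic $2\times3$ matrix of rank at most $1$ on $D$.

\smallskip
\textbf{Rational quintic.} The linear forms give a hyperplane in $H^0(\cO_{\PP^1}(5))$. The binary quartics $u$ for which this hyperplane contains $u\cdot H^0(\cO_{\PP^1}(1))$ form a space of dimension at least $3$. This again gives the matrix.

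\smallskip
\textbf{Quintic of genus $1$.} For a subscheme $Z\subseteq D$ of length $2$, the multiplication of $\operatorname{Hom}(\cI_{Z/D},\cO_D)$ with $H^0(\cI_{Z/D}(1))$ gives a scroll containing $D$ and the line spanned by $Z$. This suffices if $W=W_D$. Otherwise $W$ is the space of quadrics through $D$ and one point $p\in\Delta\setminus D$. The projection of $D$ from $p$ lies on an irreducible quadric surface, which contains no integral quintic of arithmetic genus $1$. So the projection is not an embedding, and $p$ lies on the line spanned by some $Z$.

\smallskip
\textbf{Rational normal quartic.} The space $W_D$ is spanned by the minors of the $2\times4$ Hankel matrix $M$, and also by the entries of the adjugate of the $3\times3$ Hankel matrix $M'$. It maps $\Delta\setminus D$ into the intersection of $\mathrm{Gr}(2,4)\subseteq\PP^5$ with a line. If there are at least three image points, the line lies in $\mathrm{Gr}(2,4)$. Then the row spaces of the $M(p)$, $p\in\Delta\setminus D$, share a nonzero vector, and the column combinations that annihilate it form the desired $2\times3$ matrix. If there are at most two image points, each has at least two preimages in $\Delta$ by Lemma~\ref{lem:basic}~(2). An invertible matrix is determined up to scalars by its adjugate, so these at most two adjugates have rank $1$. Choose $e\neq0$ killed by both. The entries of $\operatorname{adj}(M')e$ vanish on $\Delta$, and they are the minors of a $1$-generic $2\times3$ matrix formed by combinations of the rows of $M'$.
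\end{proof}

\subsection{Gluing the scrolls}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
One implication is in Lemma~\ref{lem:scroll}. Assume that $\Gamma$ is not ordinary. For $J\subseteq[2r]$ with $|J|=r-3$, consider $\Gamma_J\subseteq\PP^2$. Put $H=H_J$, and choose $\xi_a\in V^*$ with $\xi_a(p_b)=\delta_{ab}$ for $a,b\in J$. For each $a\in J$ there is a nonzero quadric through $\Gamma_{J\setminus a}$, and all such quadrics have the form $\xi_ah-q$ with $h\in H$ and $q\in\Sym^2H$. Define
\[
O_a=\{o\in\PP^2\mid h(o)=q(o)=0\text{ for some }\xi_ah-q\in I_2\text{ with }h\neq0\}.
\]

It is enough to find $J$ for which the sets $O_a$ have a common point $o=\{h_1=h_2=0\}$. Indeed, write the corresponding quadrics as $h_1k_{a2}-h_2k_{a1}$, where $k_{a1},k_{a2}\in H+\CC\xi_a$ are not both in $H$. The columns $(h_1,h_2)$ and $(k_{a1},k_{a2})$ form a $2\times(r-2)$ matrix with independent rows and columns. It has rank at most $1$ at every point of $\Gamma$, except possibly one that projects to $o$. Lemma~\ref{lem:basic}~(2) removes this exception, and Lemma~\ref{lem:scroll} gives a scroll.

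We also need the following remark. Suppose that $\Gamma_J$ lies on no conic and that $Q=\xi_ah-q$ and $Q'=\xi_ah'-q'$ are independent elements of $I_2$. Then
\begin{equation}\label{eq:planecubic}
hq'-h'q=h'Q-hQ'
\end{equation}
is a nonzero cubic through $\Gamma_J$, and all of its points belong to $O_a$.

\smallskip
\textbf{Case 1: some $\Gamma_J$ lies on no cubic.} By \eqref{eq:planecubic}, the quadric $Q_a=\xi_ah_a-q_a$ is unique up to a scalar. It is irreducible, so $O_a$ has at most two points. For $a\neq b$ in $J$, take the $2\times3$ matrix that Lemma~\ref{lem:P4} provides for $\Gamma_{J\setminus\{a,b\}}$. Some nonzero column combination $(h_1,h_2)$ vanishes at $p_a$ and $p_b$. An independent one vanishes at $p_b$, and the determinant of the two is a nonzero multiple of $Q_a$. Hence the point $h_1=h_2=0$ lies in $O_a$, and by symmetry in $O_b$.

Pairwise intersecting sets of size at most $2$ with no common point are sides of one triangle. So if the $O_a$ have no common point, then $O_a=O_b$ consists of two points for some $a\neq b$, because $|J|\geq4$. After rescaling, $h_a$ and $h_b$ are proportional and $q_a\equiv q_b$ modulo $h_a$. Then $Q_a-Q_b$ is a nonzero reducible element of $I_2$, a contradiction.

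\smallskip
From now on, every $\Gamma_J$ lies on a cubic.

\smallskip
\textbf{Case 2: some $\Gamma_J$ lies on an irreducible cubic $E$.} Then $\Gamma_J$ lies on no conic. We show that each $O_a$ contains the singular point of $E$ or all of $E$, which gives a common point. Fix $0\neq Q=\xi_ah-q\in I_2$, and let $\widetilde E\subseteq\{Q=0\}\subseteq\PP^3$ be the closure of the graph of $q/h$ over $E$. If $h$ and $q$ have $3-n$ common zeros on the normalization of $E$, counted with multiplicity, then $\widetilde E$ has degree $3+n$ and multiplicity $n$ at $p_a$. It contains the points of $\Gamma_{J\setminus a}$ at which $h\neq0$. There are at least $r+1$ of them, and $r+3$ if $n=3$.

Let $p$ be one of these points that does not lie over the singular point of $E$. There is a cubic cone $K_p$ with vertex $p$ containing $\Gamma_{J\setminus a}$. Its local intersection numbers with $\widetilde E$ add up to at least $r+3+n$, and to at least $r+8$ if $n=3$. This exceeds $3(3+n)$, so $\widetilde E\subseteq K_p$. Both $\widetilde E$ and the quadric are smooth at $p$, so projection from $p$ maps $\widetilde E$ birationally onto a curve of degree $2+n$. Hence $n\leq1$.

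Suppose that no singular point of $E$ is a common zero of $h$ and $q$. Then $E$ contains the length $2$ scheme $h=q=0$. So $n=1$, and $E$ has an equation $hq'-h'q$. The quadric $Q'=\xi_ah'-q'$ contains $\widetilde E$ and is independent of $Q$. For each $p$ as above, $K_p$ is the cone over $\widetilde E$, whose equation is $Q(p,\cdot)Q'-Q'(p,\cdot)Q$. So a point $p'\in\Gamma_{J\setminus a}$ with $Q'(p')\neq0$ satisfies $Q(p,p')=0$ for all these $p$, and it must be the vertex of $Q$. By Lemma~\ref{lem:basic}~(2) there is no such point. Thus $Q'\in I_2$, and $E\subseteq O_a$ by \eqref{eq:planecubic}.

\smallskip
\textbf{Case 3: every $\Gamma_J$ lies on a reducible cubic.} Then a smooth conic contains all but at most two points of each $\Gamma_J$. Let $|A|=r-4$. Each $p\in\Gamma_A$ is the vertex of a rank $3$ quadric cone $K_p$ that misses at most two points of $\Gamma_A$. By counting pairs, we find $p\neq p'$ with $p\in K_{p'}$ and $p'\in K_p$. The cubic curve $D$ residual to the line $pp'$ in $K_p\cap K_{p'}$ contains at least $r-2\geq10$ points of $\Gamma_A$, so it is a twisted cubic. For each of these points $p''$, the cone $K_{p''}$ is the cone over $D$, because the two conics share at least seven points. A point off $D$ lies on a single secant or tangent line, hence on at most two of these cones. If three points of $\Gamma_A$ were off $D$, one of the cones would miss all three. So at most two points are off $D$. By Lemma~\ref{lem:basic}~(2) they impose at most one condition on the quadrics through $D$, and $\Gamma_A$ lies on a pencil of quadrics.

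If some $\Gamma_J$ lies on no conic, then for each $a\in J$ the cubic \eqref{eq:planecubic} contains the conic through $r+1$ of the points of $\Gamma_J$. This conic lies in every $O_a$. Finally, suppose that every $\Gamma_J$ lies on a conic. The Gale dual of a set of points on a rational normal curve lies on a rational normal curve \cite[Section~3]{EP00}, so any $r+3$ points of $\Gamma$ lie on one. Since $r+2$ of them already determine it, $\Gamma$ lies on a rational normal curve, and hence on a scroll.
\end{proof}

\subsection{Lifting configurations on a scroll}

The next proof imitates the description of a tetragonal curve as a complete intersection on a threefold scroll \cite{Sch86}.

\begin{proposition}\label{prop:scrolllift}
If $\Gamma$ lies on a scroll, then it has a lift.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:algebraize}, it suffices to find a formal curve whose branches are not concurrent lines.

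Suppose first that $\Gamma$ lies on a rational normal curve, say that $p_l$ is proportional to $\nu(z_l)$ with $\nu(z)=(1,z,\ldots,z^{r-1})$. Put $\sigma=\prod_l(z-z_l)$, $\gamma=\nu/\sigma$ and $\eta=\sigma\,dz$. For $G\in S_d$, the form $G(\gamma)\eta$ has no pole at the $z_l$ if $d\leq1$, and no pole elsewhere if $d\geq2$. By Remark~\ref{rem:branches}, the germs of $\gamma$ at the $z_l$ give a formal curve. They are not lines.

Now suppose that $\Gamma$ lies on no rational normal curve. Let $M$ be the matrix of the scroll. After a row operation, its rows satisfy $M_2(p_l)=z_lM_1(p_l)$ for some $z_l\in\CC$. The row $M_2-zM_1$ defines an exact sequence
\[
0\to\cO(-1)^{r-2}\to V^*\otimes\cO\to\mathcal{E}\to0
\]
on $\PP^1$, where $\mathcal{E}$ is a bundle of rank $2$ and degree $r-2$. We view $\Gamma$ inside the ruled surface $\Sigma=\PP(\mathcal{E}^*)$, with $p_l$ over $z_l$. Each fiber contains at most two of the points, so the kernel $\mathcal{F}$ of the evaluation of $\Sym^2\mathcal{E}$ at $\Gamma$ has degree $3(r-2)-2r$. All global sections of $\Sym^2\mathcal{E}$ come from $S_2$, so $h^1(\mathcal{F})=1$. Therefore
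\[
\mathcal{F}\cong\cO(b_1)\oplus\cO(b_2)\oplus\cO(-2),\qquad b_1\geq b_2\geq-1,\quad b_1+b_2=r-4.
\]
The first two summands give sections $q_i$ of $(\Sym^2\mathcal{E})(-b_i)$. They define divisors on $\Sigma$ that contain $\Gamma$ and have intersection number $4(r-2)-2(r-4)=2r$. We check that these divisors have no common component, so that they meet transversally in $\Gamma$.

Suppose that they share a fiber. The kernel $\mathcal{F}'$ defined by the points off this fiber has degree at most $\deg\mathcal{F}+2$, and it contains $\cO(b_1+1)\oplus\cO(b_2+1)\oplus\cO(-2)$. So the two are equal, and $2r-2$ of the points impose dependent conditions on quadrics, which is false.

Suppose next that $q_1$ and $q_2$ have a common zero on the general fiber. The tensor $\Theta(z)=\sum_lp_l^2/(z-z_l)$ is killed by the entries of $M_2-zM_1$, so it lies in $\Sym^2\mathcal{E}_z^*$. By \eqref{eq:sd}, $\Theta(z)\,dz$ is regular at infinity. So it defines a map $\mathcal{F}\to\omega_{\PP^1}$, which must kill $q_1$ and $q_2$. Hence $\Theta(z)$ has rank at most $1$ for general $z$. For each $k$ in its kernel, Lemma~\ref{lem:basic}~(1) gives $k'\in V^*$ with $k(p_l)=(z_l-z)k'(p_l)$ for all $l$. This adds an independent column to $M$. By Lemma~\ref{lem:scroll}, $\Gamma$ lies on a rational normal curve, a contradiction.

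For $\ell\in H^0(\mathcal{E}(-b_2))$, consider
\[
\widetilde C=\{q_1=q_2-x_0\ell=0\}\subseteq\PP(\mathcal{E}^*\oplus\cO).
\]
It meets $\Sigma=\{x_0=0\}$ in $\Gamma$. Every surface in this $\PP^2$-bundle meets $\Sigma$ in at least a curve, so $\widetilde C$ is a complete intersection curve. Since $b_1+b_2=r-4$, adjunction gives $\omega_{\widetilde C}\cong\cO(1)$. By Remark~\ref{rem:branches} we obtain a formal curve.

Suppose that its branches are the lines $w+\CC p_l$. The minors of $M$ vanish on these lines, so they are all singular at $w$. By $1$-genericity, $M(w)=0$. The solutions of $M(w)=0$ form a space of dimension at most $1$, so $M(p_l)\neq0$ for at least $2r-1$ of the points. For these $l$ the branch stays in the fiber over $z_l$, and the second equation of $\widetilde C$ gives $\ell(p_l)=2q_2(w,p_l)$. So the values of $\ell$ at these points lie in a fixed space of dimension at most $1$. But evaluation at these points has rank at least $4$ on $H^0(\mathcal{E}(-b_2))$. Indeed, this space contains $V^*$ if $b_2=-1$, and it is a subspace of $V^*$ of dimension at least $r-2b_2\geq4$ if $b_2\geq0$. So a general $\ell$ gives a lift.
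\end{proof}

\section{The locus of hyperplane sections of canonical curves}

\subsection{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Gamma$ has a lift and that $\tau=0$. After a translation, the formal curve of the lift has $v_{l,1}=0$ for all $l$. The lift is not a cone, so there is a least $d\geq4$ with $(v_{l,d-2})_l\neq0$. Then $F_d=0$, and \eqref{eq:order} shows that $\Rel_d\neq0$. This contradicts Lemma~\ref{lem:descend}.

It remains to prove the converse in (1), and (2). If $\Gamma$ lies on a scroll, it has a lift by Proposition~\ref{prop:scrolllift}. Otherwise $\Gamma$ is ordinary by Theorem~\ref{thm:dichotomy}, and Theorem~\ref{thm:universal} applies.
\end{proof}

\subsection{Comparison with the Wahl map}\label{sec:wahl}

The vanishing theorem for points implies Wahl's vanishing for the curves through them. For smooth curves of genus at least $11$ and Clifford index at least $3$, the first assertion below is the theorem of \cite{ABS17}, which we have not used.

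\begin{proposition}\label{prop:wahl}
Let $C$ be a canonical curve with an ordinary hyperplane section $\Gamma\in\mathbf{S}(r,2r)$. Then $H^1(\cI_C^2(d))=0$ for all $d\geq3$. If $C$ is smooth, then $\tau(\Gamma)=1+\cork\Phi_C$.
\end{proposition}

\begin{proof}
The hyperplane meets $C$ transversally, so there are exact sequences
\[
0\to\cI_C^2(d-1)\to\cI_C^2(d)\to\cI_\Gamma^2(d)\to0.
\]
Let $d\geq4$. The ideal of $C$ surjects onto $I$, so the sequence is exact on global sections by Theorem~\ref{thm:square}. Also $H^1(\cI_\Gamma^2(d))=0$ by Lemma~\ref{lem:rigid}~(2). Hence $H^i(\cI_C^2(d-1))$ injects into $H^i(\cI_C^2(d))$ for $i=1,2$, and Serre vanishing shows that these groups are zero. The sequence with $d=3$ now gives $\Rel_3^*\cong H^2(\cI_C^2(2))$.

If $C$ is smooth with normal bundle $\mathcal{N}$, this group is $H^1(\mathcal{N}^*(2))=H^0(\mathcal{N}(-1))^*$. It has dimension $g+\cork\Phi_C$; see \cite{Wah97,CDS20}. Since $\dim\Rel_3=g-1+\tau(\Gamma)$, the formula follows.
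\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
(1) The graded Betti numbers of $C$ and $\Gamma$ agree. If $\Gamma$ lay on a scroll, its linear strand would contain the Eagon--Northcott complex of the scroll, so $K_{g-4,1}(C,\omega_C)\neq0$. By Voisin \cite{Voi88} and Schreyer \cite{Sch91}, this group vanishes when the Clifford index is at least $3$. So $\Gamma$ is ordinary by Theorem~\ref{thm:dichotomy}. We conclude by Proposition~\ref{prop:wahl} and Theorem~\ref{thm:main}~(2).

(2) The locus of sections of smooth curves is irreducible, because the Hodge bundle is irreducible and the monodromy group of the hyperplane section is the full symmetric group. It is contained in $\{\tau>0\}$ by Theorem~\ref{thm:main}. A general curve of genus $g\geq13$ has Clifford index at least $3$ and surjective Wahl map \cite{CHM88}. By (1), its general section lies in the open subset $\mathcal{U}$ of the reduced locus $\{\tau>0\}$ on which $\Gamma$ is ordinary and $\tau=1$. \'Etale locally on $\mathcal{U}$, we can choose the vectors $p_l$ and a nontrivial solution of \eqref{eq:cubic}. The equations of the lift are then obtained by solving linear systems of constant rank, and its Hilbert function is constant. So the lifts form a flat family, and they are smooth over an open subset of $\mathcal{U}$. Thus the locus of sections of smooth curves contains a nonempty open subset of $\{\tau>0\}$.
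\end{proof}

\end{document}
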